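# Linearly many colours suffice to recolour graphs with no $K_t$ minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $C$ such that, for every $K_t$-minor-free graph and every $k\ge Ct$, all $k$-colourings are Kempe equivalent. This answers a question of Bonamy, Heinrich, Legrand-Duchesne and Narboni, and establishes the linear form of a 1981 conjecture of Las Vergnas and Meyniel. The best previous bound was $O(t\sqrt{\log t})$. In fact it suffices to recolour one vertex at a time, and $n^{1+o(1)}$ steps are enough for a graph on $n$ vertices. The main ingredient is a new sufficient condition for a clique minor of linear order.

## 1. Introduction

Graphs are finite and simple, and colourings are proper. A *Kempe change* swaps the two colours on a component of the subgraph induced by two colour classes. A *move* changes the colour of one vertex and keeps the colouring proper. Every move is a Kempe change. We write $\operatorname{ch}(G)$ for the list chromatic number.

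### Previous results

Las Vergnas and Meyniel [11] proposed a recolouring version of Hadwiger's conjecture: all $t$-colourings of a $K_t$-minor-free graph are equivalent under Kempe changes. Bonamy, Heinrich, Legrand-Duchesne and Narboni [2] showed that this fails even with $(3/2-\varepsilon)t$ colours. They asked whether $Ct$ colours suffice for some constant $C$ [2, Question 1.7].

The best upper bound, as recorded in [2] and to our knowledge not improved since, comes from degeneracy. The $k$-colourings of a $D$-degenerate graph are connected by Kempe changes if $k\ge D+1$ [11], and by moves if $k\ge D+2$ [4, 7]. Kostochka [10] and Thomason [17] showed that the maximum degeneracy of a $K_t$-minor-free graph is $\Theta(t\sqrt{\log t})$. So $O(t\sqrt{\log t})$ colours suffice.

Much more is known about the *existence* of colourings. Delcourt and Postle [5] proved the bound $O(t\log\log t)$, and in 2026 Norin and Steiner [13] proved the bound $O(t)$; see also [16]. OpenAI [14] extended the linear bound to list colouring, and Gu and Xu [9] gave a shorter proof.

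Such bounds do not by themselves give recolourability by moves. For example, $K_{n,n}$ minus a perfect matching has list chromatic number $O(\log n)$, yet it has an $n$-colouring that admits no move.

### New results

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $t\ge2$, let $G$ be a $K_t$-minor-free graph on $n$ vertices, and let $k\ge Ct$. Then any two $k$-colourings of $G$ are connected by a sequence of moves. In particular, they are Kempe equivalent. Moreover, a shortest such sequence has length*

1. *at most $n^{1+o(1)}$, uniformly in $t$ and $k$, and*
2. *at most $f(t)\,n$, where $f$ depends only on $t$.*

By [2], the number of colours is optimal up to the value of $C$, even for Kempe changes.

The list analogue of Theorem 1 for moves is false. Take a $K_t$-minor-free graph of minimum degree $\Omega(t\sqrt{\log t})$ and give its vertices distinct colours. Let the list of each vertex consist of the colours on its closed neighbourhood. Then no move is possible, although there are other colourings from these lists.

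We derive Theorem 1 from the following result. Throughout, $t_0$ is a sufficiently large absolute constant.

**Theorem 2.** *Let $t\ge t_0$, let $G$ be a $K_t$-minor-free graph on $n$ vertices, and let $P$ be a set of at least $2\operatorname{ch}(G)+10^7t$ colours. Let $\alpha$ be any colouring of $G$, and let $\beta$ be a colouring with colours in $P$. Then $\alpha$ can be transformed into $\beta$ by*
$$O(n\log n)+n\exp\big(O((\log\log t)^2)\big)$$
*moves, each of which assigns a colour of $P$.*

The core of the paper is a statement about minors. Say that a vertex *misses* a set if it has no neighbour in that set.

**Theorem 3.** *Let $t\ge t_0$ and $q=9\cdot10^6\,t$. Let $V_1,\dots,V_q$ be pairwise disjoint, possibly empty, vertex sets in a $K_t$-minor-free graph $G$. Then at least half of the vertices of $G$ miss more than $\sqrt t$ of these sets.*

In particular, a graph with $k$ disjoint dominating sets has a clique minor of order $\Omega(k)$. The dominating sets need not be connected.

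### Results that we use

Theorems 2 and 3 rely on one external result.

**Theorem A** (Norin and Postle [12, Theorem 3.2]). *There is a constant $C_A$ such that, for $t\ge3$, every $K_t$-minor-free bipartite graph with parts of sizes $a$ and $b$ has at most $C_At\sqrt{\log t}\sqrt{ab}+(t-2)(a+b)$ edges.*

We use it in the following form.

**Lemma 4.** *There is a constant $C_0$ such that, if $t\ge3$, $G$ is $K_t$-minor-free and $B\subseteq V(G)$, then at most $C_0|B|\log t$ vertices outside $B$ have at least $2t$ neighbours in $B$.*

*Proof.* Let $a$ be the number of these vertices, and let $b=|B|$. Theorem A gives $a\le C_A\sqrt{ab\log t}+b$. Hence $a\le2b$ or $a\le4C_A^2\,b\log t$. ∎

To pass from Theorem 2 to Theorem 1 we use the linear list Hadwiger theorem.

**Theorem B** ([14]; [9, Theorem 1.2]). *There is a constant $C_B$ such that $\operatorname{ch}(G)\le C_Bt$ for every $t\ge2$ and every $K_t$-minor-free graph $G$.*

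Two further results, stated in Section 5, are needed only for the bound $f(t)n$.

## 2. Proof of Theorem 3

In Sections 2–4 we assume $t\ge t_0$. Asymptotic notation in this section refers to $t\to\infty$ and is uniform over all graphs. Put
$$r=30t,\qquad m=10^5r,\qquad d=m^{0.9},\qquad g=m^{0.8}.$$
Thus $q=3m$.

### 2.1 Preliminaries

The first lemma is a standard random argument; compare [12, Lemma 3.1].

**Lemma 5.** *Let a bipartite graph have parts $X,Y$ of size $r$, and suppose that each vertex of $X$ has at most $6d$ non-neighbours in $Y$. Then it has a $K_t$ minor.*

*Proof.* Let $Y'$ be the set of vertices of $Y$ with at most $12d$ non-neighbours in $X$. Then $|Y'|\ge r/2$. Partition $X$ uniformly at random into sets $X_1,\dots,X_t$ of size $30$. A given vertex of $Y'$ misses a given $X_i$ with probability at most $(12d/r)^{30}=O(m^{-3})$. So there is a partition in which no vertex of $Y'$ misses any $X_i$.

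Each $X_i$ has at least $r/2-180d\ge t$ common neighbours in $Y'$. Choose such a neighbour $y_i$ for each $i$, with all $y_i$ distinct. The sets $X_i\cup\{y_i\}$ are disjoint, connected and pairwise adjacent. ∎

A *system* is a bipartite graph $H$ whose parts are a set $U(H)$ of *points* and a set $Z(H)$ of *hubs*. Each hub has a *class* in $\{1,\dots,m\}$, and each point has at most one neighbour of each class. Every subgraph of a system is a system. The *weight* of $H$ is
$$w(H)=\sum_{u\in U(H)}\left(1-\frac{m-\deg_H u}{d}\right).$$
Deleting a point lowers the weight by at most $1$. Deleting an edge lowers it by $1/d$.

A system is *clean* if it has at least one point and satisfies the following conditions.

- **(C1)** Every point has degree greater than $m-d$.
- **(C2)** Every hub has degree greater than $d/8$.
- **(C3)** For every nonempty set $X$ of points, fewer than $8|X|$ hubs have all their neighbours in $X$.

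**Lemma 6.** *If $\sigma\ge0$ and $w(H)>|Z(H)|/8+\sigma$, then $H$ has a clean subgraph $H'$ with $w(H')>|Z(H')|/8+\sigma$.*

*Proof.* Let $H'$ be a minimal induced subgraph satisfying the inequality. Its weight is positive, so it has a point. Deleting any nonempty vertex set from $H'$ strictly decreases $w-|Z|/8$.

For a point $u$, the decrease is $1-(m-\deg u)/d$, which gives (C1). For a hub $x$, it is $(\deg x)/d-1/8$, which gives (C2). For a set $X$ of points together with $j$ hubs whose neighbours all lie in $X$, it is at most $|X|-j/8$, which gives (C3). ∎

**Proposition 7.** *Every $K_t$-minor-free system $H$ satisfies $w(H)\le|Z(H)|/4$.*

*Proof of Theorem 3 from Proposition 7.* Let $n=|V(G)|$. Let $X$ be the set of vertices that miss at most $\sqrt t$ of the sets $V_i$, and suppose that $|X|>n/2$.

Take the $m$ smallest sets $V_i$ as the classes, and let $Z$ be their union. Then $|Z|\le n/3$, so $U=X\setminus Z$ has more than $n/6$ vertices. For each $u\in U$, keep one edge to each class that $u$ does not miss. This gives a system $H\subseteq G$ with
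$$w(H)\ge\left(1-\frac{\sqrt t}{d}\right)|U|\ge\frac{|U|}2>\frac n{12}\ge\frac{|Z|}4,$$
contrary to Proposition 7. ∎

### 2.2 Proof of Proposition 7

We look for $r$ points and $r$ disjoint connected sets to which Lemma 5 applies. Each connected set will be built by joining up hubs of one class. A set of $O(r)$ points has only $O(r)$ hubs to itself, and we can afford to discard their classes. So we begin with a small set $S$ of hubs whose removal breaks the system into small pieces, and we try to join up only hubs of $S$. This consumes far fewer than $|S|$ vertices. If $S$ was chosen as small as possible, a large component survives, and it contains the points we need.

Suppose that the proposition is false.

#### Step 1. An extremal choice

A set $S\subseteq Z(H)$ *shatters* $H$ if every component of $H-S$ has fewer than $r$ points. Consider pairs $(H,S)$ in which $H$ is a $K_t$-minor-free system, $S$ shatters $H$, and
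$$w(H)>\frac{|Z(H)|}{8}+\frac{|S|}{8}.\tag{1}$$
A counterexample to the proposition gives such a pair, with $S=Z(H)$. Choose a pair with $|S|$ minimum.

By Lemma 6 we may assume that $H$ is clean: we pass to a clean subgraph and intersect $S$ with it. Write $U=U(H)$ and $Z=Z(H)$.

Call the components of $H-S$ *pieces*. Each piece has fewer than $r$ points. By (C2) and (C3), it has fewer than $8r$ hubs. By (C1), every point therefore has more than $m-d-8r\ge2t$ neighbours in $S$. Hence $S\ne\emptyset$, and (C3) and Lemma 4 give
$$|Z|<8|U|\le8C_0|S|\log t.\tag{2}$$

#### Step 2. Selecting classes

Form a set $T$ of classes by including each class independently with probability $\varepsilon=1/200$. A hub is *selected* if its class is in $T$. Let $S_T$ be the set of selected hubs in $S$.

Let $K$ be a piece, and let $\Pi$ be a set of unordered pairs of distinct points of $K$. Let $Y(\Pi)$ be the set of hubs of $K$ that are adjacent to both points of some pair in $\Pi$. Define
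$$\Delta(\Pi)=2\cdot\#\{\text{selected hubs in }Y(\Pi)\}-\#\{\text{unselected hubs in }Y(\Pi)\},$$
$$\xi(K)=\max_{|\Pi|\le\sqrt m}\Delta(\Pi),\qquad \xi=\sum_K\xi(K).$$
The empty set $\Pi$ is allowed, so $0\le\xi(K)\le16r\le m$.

**Claim 1.** *We can choose $T$ so that $|T|\ge250r$, $|S_T|\le|S|/100$ and $\xi\le|S|/200$.*

*Proof.* Hubs of the same class have disjoint neighbourhoods. So by (C2), a piece $K$ contains at most $8r/d\le m^{0.1}$ hubs of each class.

Fix $\Pi$. Let $x_c\in[0,1]$ be $m^{-0.1}$ times the number of hubs of class $c$ in $Y(\Pi)$. Then
$$\mathbb E\,e^{m^{-0.1}\Delta(\Pi)}=\prod_{c=1}^m\big(\varepsilon e^{2x_c}+(1-\varepsilon)e^{-x_c}\big)\le1.$$
The inequality holds because $\varepsilon e^{2x}+(1-\varepsilon)e^{-x}$ is convex and is at most $1$ at both $x=0$ and $x=1$. Hence $\Pr[\Delta(\Pi)\ge m^{0.7}]\le e^{-m^{0.6}}$.

There are at most $m^{2\sqrt m}$ choices of $\Pi$ in $K$ with $|\Pi|\le\sqrt m$. Therefore
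$$\mathbb E\,\xi(K)\le m^{0.7}+m\cdot m^{2\sqrt m}e^{-m^{0.6}}\le2m^{0.7}.$$
A piece without hubs has $\xi(K)=0$. By (C2), at most $8|U|/d$ pieces contain a hub. Using (2), we obtain
$$\mathbb E\,\xi\le16m^{-0.2}|U|=o(|S|).$$

By Markov's inequality, $\xi\le|S|/200$ with probability $1-o(1)$, and $|S_T|\le|S|/100$ with probability at least $1/2$. Finally, $|T|$ is binomial with mean $500r$, so $|T|\ge250r$ with probability $1-o(1)$. ∎

Fix such a set $T$.

#### Step 3. Building connected sets

We maintain a family of pairwise disjoint connected vertex sets of $H$, called *bags*. Each bag is labelled by a class in $T$. Initially the bags are the singletons $\{x\}$ with $x\in S_T$, each labelled by the class of $x$. A vertex is *free* if it is in no bag.

For a point $u$ and a class $c\in T$, let $B_c(u)$ be the bag containing the neighbour of $u$ of class $c$. If $u$ has no such neighbour, or that neighbour is free, then $B_c(u)$ is undefined.

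A pair of distinct points of a piece $K$ is *dead* if no free unselected hub of $K$ is adjacent to both.

Apply the following two operations, in any order, until neither is possible.

- **Merge.** Suppose that a free unselected hub $y$ has free neighbours $u,v$, and that $B_c(u)$ and $B_c(v)$ are defined and distinct for some $c\in T$. Replace these two bags by $B_c(u)\cup B_c(v)\cup\{u,y,v\}$, labelled $c$.
- **Activate.** Suppose that the neighbourhood of a free selected hub $x$ contains at least $g^2$ dead pairs. Create the bag $\{x\}$, labelled by the class of $x$.

Each operation uses one free hub, so the process stops. The bags remain disjoint and connected. A selected hub in a bag always lies in a bag labelled by its own class, so $B_c(u)$ has label $c$. Dead pairs stay dead. Free selected hubs lie outside $S$, so each activated hub belongs to a piece.

From now on, "bag", "free", "dead" and $B_c(u)$ refer to the final state. Let $S'$ be the set of hubs in bags.

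**Claim 2.** *We have $|S'|\le|S|/20$, and at most $|S|/20$ points are in bags.*

*Proof.* Let $\mu$ be the number of merges and $a$ the number of activations. Each merge reduces the number of bags by one, so
$$\mu\le|S_T|+a.\tag{3}$$

Consider a piece $K$. Suppose that $a_K$ of its hubs were activated and $\mu_K$ of its hubs served as the hub $y$ in a merge. We show that
$$2a_K\le\mu_K+\xi(K).$$
This is clear if $a_K=0$. Otherwise, choose $\lfloor\sqrt m\rfloor$ dead pairs of $K$ independently and uniformly at random. The piece has fewer than $m^2$ pairs of points. So the neighbourhood of a given activated hub contains none of the chosen pairs with probability at most
$$(1-g^2/m^2)^{\lfloor\sqrt m\rfloor}=(1-m^{-0.4})^{\lfloor\sqrt m\rfloor}<1/m.$$
As $K$ has fewer than $m$ hubs, there is a set $\Pi$ of at most $\sqrt m$ dead pairs such that $Y(\Pi)$ contains every activated hub of $K$.

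Since these pairs are dead, no unselected hub in $Y(\Pi)$ is free. Each such hub therefore served as $y$ in a merge. Thus $2a_K-\mu_K\le\Delta(\Pi)\le\xi(K)$, as required.

Summing over the pieces gives $2a\le\mu+\xi$. Together with (3) and Claim 1, this yields
$$a\le|S_T|+\xi\le\frac{3|S|}{200},\qquad\mu\le\frac{5|S|}{200}.$$
The bags contain exactly $|S_T|+a+\mu$ hubs and $2\mu$ points, and the claim follows. ∎

#### Step 4. A large component survives

Let $x$ be a free selected hub. Call a neighbour $u$ of $x$ *exceptional for $x$* if $u$ belongs to at least $g$ dead pairs contained in $N_H(x)$. Since $x$ cannot be activated, fewer than $2g$ points are exceptional for $x$.

Delete from $H$ every edge $ux$ such that $u$ is exceptional for $x$. Also delete every point that lies in a bag. By Claim 2 and (2), the weight drops by at most
$$\frac{2g|Z|}{d}+\frac{|S|}{20}=\left(\frac1{20}+o(1)\right)|S|\le\frac{|S|}{16}.$$
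By (1), the remaining weight exceeds $|Z|/8+|S|/16\ge|Z|/8+|S'|/8$. Lemma 6 gives a clean subgraph $H'$ of the remaining system with
$$w(H')>\frac{|Z(H')|}{8}+\frac{|S'|}{8}.$$

Since $|S'|<|S|$, the choice of $(H,S)$ shows that $S'\cap Z(H')$ does not shatter $H'$. So $H'-S'$ has a component $Q$ with at least $r$ points. Every vertex of $Q$ is free. We write $N'$ for neighbourhoods in $H'$.

#### Step 5. Choosing the points

Call the point sets of the components of $Q-S$ *cells*. The cells partition the points of $Q$. Each cell lies in a piece, so it has fewer than $r$ points. If $x$ is a hub of $Q-S$, then $N'(x)$ lies in a single cell.

Since $Q$ is connected, we can order its hubs $y_1,y_2,\dots$ so that each hub after the first shares a neighbour in $Q$ with an earlier one. Build a set $R$ by adding cells one at a time: first the cells meeting $N'(y_1)$, then the remaining cells meeting $N'(y_2)$, and so on. Stop as soon as $|R|\ge r$, and let $y_j$ be the hub being processed at that time. Then
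$$r\le|R|<2r.$$

Let $\Gamma$ be the graph on $R$ in which two points are adjacent if they have a common neighbour in $Q$. Each cell in $R$ is connected in $\Gamma$, and each cell after the first is adjacent to an earlier one. So $\Gamma$ is connected.

**Claim 3.** *There is a connected set $D$ in $\Gamma$ with $|D|\le3+48r/d$ such that every point of $R$ is within distance $2$ of $D$ in $\Gamma$.*

*Proof.* We use the greedy construction of Duchet and Meyniel [6]. Start with $I=D=\{u\}$ for some $u\in R$. While some point is at distance at least $3$ from $I$, choose one at distance exactly $3$. Add it to $I$, and add a shortest path from it to the old set $I$ to $D$.

At the end, $D$ is connected, $|D|\le3|I|$, and every point is within distance $2$ of $I$. The points of $I$ are pairwise at distance at least $3$.

Every point $u\in R$ is adjacent in $Q$ either to $y_j$ or to a hub $x_u$ with $N'(x_u)\subseteq R$. Indeed, if the cell of $u$ has more than one point, then $u$ is adjacent to a hub of $Q-S$. Otherwise $u$ is adjacent to some $y_i$ with $i\le j$, and $N'(y_i)\subseteq R$ when $i<j$.

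At most one point of $I$ is adjacent to $y_j$ in $Q$. For the other points $u\in I$, the sets $N'(x_u)$ are pairwise disjoint subsets of $R$. By (C2) for $H'$, each has more than $d/8$ points. Hence $|I|\le1+16r/d$. ∎

#### Step 6. The minor

Let $T_1$ be obtained from $T$ by removing the class of every selected hub $x$ of $Q$ with $N'(x)\cap R\ne\emptyset$. Such a hub is free, so it is not in $S$. As $R$ is a union of cells, it follows that $N'(x)\subseteq R$. By (C3) for $H'$, there are fewer than $16r$ such hubs. Thus
$$|T_1|\ge234r.$$

Let $u\in R$ and $c\in T_1$. If $u$ has a neighbour of class $c$ in $H'$, then that neighbour is not in $Q$, so it is in $S'$. By (C1) for $H'$, we conclude that
$$\text{for each }u\in R,\text{ the bag }B_c(u)\text{ is defined for all but at most }d\text{ classes }c\in T_1.\tag{4}$$

Say that points $u,v$ *agree on $c$* if $B_c(u)$ and $B_c(v)$ are defined and equal.

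**Claim 4.** *Two points that are adjacent in $\Gamma$ agree on all but at most $3d$ classes of $T_1$.*

*Proof.* No merge is possible. So if two free points have a common free unselected neighbour in $H$, then they agree on every class for which both of their bags are defined.

Let $u,v\in R$ have a common neighbour $x$ in $Q$. If $x$ is unselected, the claim follows from this observation and (4).

Suppose that $x$ is selected. Then $N'(x)\subseteq R$, and $|N'(x)|>d/8>2g+2$. The edges $ux$ and $vx$ belong to $H'$, so neither $u$ nor $v$ is exceptional for $x$. Hence there is a point $z\in N'(x)\setminus\{u,v\}$ such that neither $\{u,z\}$ nor $\{v,z\}$ is dead.

Each of these two pairs has a common free unselected neighbour in $H$. So $u$ and $v$ agree on every class $c$ for which $B_c(u)$, $B_c(z)$ and $B_c(v)$ are all defined. By (4), this excludes at most $3d$ classes of $T_1$. ∎

Fix $u_0\in D$. Let $T_2$ be the set of classes $c\in T_1$ such that $B_c(u_0)$ is defined and every point of $D$ agrees with $u_0$ on $c$. Apply (4) to $u_0$, and Claim 4 to the edges of a spanning tree of $\Gamma[D]$. This gives
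$$|T_2|\ge|T_1|-3d|D|\ge234r-144r-9d\ge r.$$

The bags $B_c(u_0)$ with $c\in T_2$ have different labels, so they are pairwise disjoint. They are connected, and they are disjoint from $R$ because all points of $R$ are free.

By Claims 3 and 4, each $u\in R$ agrees with $u_0$ on all but at most $6d$ classes of $T_2$. For each class $c$ on which they agree, $u$ has a neighbour in $B_c(u_0)$.

Contract $r$ of these bags and keep $r$ points of $R$. By Lemma 5, $H$ has a $K_t$ minor. This contradiction proves Proposition 7, and hence Theorem 3. ∎

## 3. Moving almost all vertices into a small palette

Put
$$\gamma=(\log t)^{-5},\qquad b=\lceil(\log t)^7\rceil,\qquad\ell=\lceil\log_2(2/\gamma)\rceil,\qquad L=b^\ell.$$
Then $L=\exp(O((\log\log t)^2))$. In particular, $L\le\sqrt t$.

**Lemma 8.** *Let $G$ be a $K_t$-minor-free graph on $n$ vertices, and let $A$ be a set of $q$ colours. From any colouring of $G$, we can reach a colouring in which at most $\gamma n$ vertices have colours outside $A$. This takes at most $Ln$ moves, each of which assigns a colour of $A$.*

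*Proof.* Suppose that more than $\gamma n$ vertices have colours outside $A$ in the current colouring. It suffices to reduce their number using at most $L$ moves that assign colours of $A$. For $c\in A$, let $N_c(v)$ be the set of neighbours of $v$ that have colour $c$ in the current colouring.

*A set that will stay fixed.* We first find a set $F$ with $|F|\le\gamma n/4$ that meets every set $N_c(v)$ of size greater than $b$. Include each vertex independently with probability $\gamma/8$. Then add one vertex from each such set that has not been met. The expected size of the result is at most
$$\gamma n/8+qn\,e^{-\gamma b/8}\le\gamma n/4,$$
so a suitable $F$ exists.

*Levels.* The next construction is in the spirit of the whitening procedure for random colourings [15]. Let $W_0=V(G)$. Given $W_i$, let $W_{i+1}$ consist of $F$ together with every $v\in W_i$ for which at most $\sqrt t$ colours of $A$ are absent from $N(v)\cap W_i$. Then $W_0\supseteq W_1\supseteq\dots\supseteq F$.

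Theorem 3, applied to the colour classes in $G[W_i]$, gives $|W_{i+1}|\le|F|+|W_i|/2$. Consequently
$$|W_\ell|\le2|F|+2^{-\ell}n\le\gamma n.$$
So some vertex $v\notin W_\ell$ has a colour outside $A$.

For $0\le i<\ell$, a vertex $u\in W_i\setminus W_{i+1}$ has *level* $i$. Call $c\in A$ *available* for $u$ if $N_c(u)\cap W_i=\emptyset$. More than $\sqrt t$ colours are available for $u$. If $c$ is available for $u$, then every vertex of $N_c(u)$ has level less than $i$. Moreover, $N_c(u)$ avoids $F$, so $|N_c(u)|\le b$.

*Planning the moves.* Start with $M=\{v\}$. While some $u\in M$ has no target colour, choose an available colour $\tau(u)$ that differs from all targets chosen so far, and add $N_{\tau(u)}(u)$ to $M$.

Each vertex adds at most $b$ vertices, all of lower level. So at every stage
$$|M|\le1+b+\dots+b^{\ell-1}\le L\le\sqrt t.$$
Hence an unused available colour always exists.

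*Making the moves.* Give the vertices of $M$ their target colours in nondecreasing order of level. Consider the turn of $u$. Every neighbour that originally had colour $\tau(u)$ lies in $M$ and has lower level, so it has already received its own target. All targets are distinct, so no neighbour of $u$ now has colour $\tau(u)$. Thus the colouring stays proper.

All assigned colours belong to $A$, and $v$ now has a colour in $A$. ∎

**Remark.** If $n\le t(\log t)^5$, we may start Lemma 8 from $n$ distinct colours, and we obtain $\chi(G)\le q+t$. Combined with the reduction of Delcourt and Postle [5] to graphs on $O(t\log^4t)$ vertices, this gives another proof of the Norin–Steiner theorem.

## 4. Proof of Theorem 2

Choose disjoint sets $A,P_1,P_2\subseteq P$ with
$$|A|=q,\qquad|P_1|=|P_2|=\operatorname{ch}(G)+2t.$$
We maintain a colouring, a set $B\subseteq V(G)$ and an index $i\in\{1,2\}$ such that
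$$\text{every vertex outside }B\text{ has a colour in }A\cup P_i.\tag{5}$$
Start with the colouring $\alpha$, the set $B=V(G)$ and $i=1$. While $B\ne\emptyset$, perform the following round.

Let $B^+$ consist of $B$ and all vertices with at least $2t$ neighbours in $B$. By Lemma 4,
$$|B^+|\le(1+C_0\log t)|B|.$$

**First, recolour $G-B^+$ from $P_{3-i}$.** Give each $v\notin B^+$ the list of those colours of $P_{3-i}$ that do not appear on $N(v)\cap B$. Each list has at least $\operatorname{ch}(G)$ colours, so $G-B^+$ has a colouring from these lists. Assign it one vertex at a time. By (5), colours of $P_{3-i}$ previously appeared only on $B$, so each step is a valid move.

**Second, apply Lemma 8 to $G[B^+]$ with the palette $A$.** No vertex outside $B^+$ now has a colour in $A$. So all of these moves are valid in $G$.

Let $B_{\rm new}$ be the set of vertices of $B^+$ whose colours are still outside $A$. Then
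$$|B_{\rm new}|\le\gamma(1+C_0\log t)|B|\le|B|/2,$$
and (5) holds for $B_{\rm new}$ and the index $3-i$. This completes the round.

After at most $1+\log_2n$ rounds, $B$ is empty. A round takes at most $n+L|B^+|$ moves, and the sizes of the sets $B$ sum to at most $2n$. So the total number of moves is at most
$$n(1+\log_2n)+2L(1+C_0\log t)\,n.$$

The colouring now uses only colours of $A\cup P_i$. Fix colourings $\varphi_1$ and $\varphi_2$ of $G$ with colours in $P_1$ and $P_2$, respectively. We can pass between two colourings with disjoint sets of colours in $n$ moves. So we reach $\varphi_1$ in at most $2n$ further moves, going through $\varphi_2$ if $i=1$.

The same procedure takes $\beta$ to $\varphi_1$, and every colouring in that sequence uses only colours of $P$. Following the first sequence by the reverse of the second proves the theorem. ∎

## 5. Proof of Theorem 1

### Connectivity and the bound $n^{1+o(1)}$

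Let $t'=\max\{t_0,\min\{t,n+1\}\}$. Then $G$ is $K_{t'}$-minor-free and $t'\le t_0t$. By Theorem B, there is an absolute integer constant $C_1$ such that Theorem 2, with $t'$ in place of $t$, applies to every palette of at least
$$p=C_1t$$
colours. So for $k\ge p$, any two $k$-colourings are connected by moves. Since $t'\le\max\{t_0,n+1\}$, the number of moves is $n^{1+o(1)}$, uniformly in $t$ and $k$.

### The bound $f(t)n$

For $X\subseteq V(G)$, let $\partial X$ be the set of vertices outside $X$ with a neighbour in $X$. We use two known results.

- Böhme, Kawarabayashi, Maharry and Mohar [1] (see also [8]): for every $t$ there is $N(t)$ such that every $\lceil31(t+1)/2\rceil$-connected $K_t$-minor-free graph has at most $N(t)$ vertices.
- Norin and Postle [12, Lemma 7.1]: if a nonempty graph $G$ has minimum degree at least $6\kappa$, then there are a nonempty set $X$ with $|\partial X|\le3\kappa$ and a matching $M$ from $\partial X$ into $X$, saturating $\partial X$, such that $G[X\cup\partial X]/M$ is $\kappa$-connected.

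Take $\kappa=16(t+1)$ and $s=6\kappa$, and assume $N(t)\ge1$. Then every nonempty $K_t$-minor-free graph has a nonempty vertex set $X$ with
$$|X|\le N(t),\qquad|\partial X|\le s.\tag{6}$$
Indeed, a single vertex of degree less than $s$ will do. If there is none, apply the two results and note that the contracted graph has $|X|$ vertices.

Let $\rho=\rho(t)$ bound the number of moves given by Theorem 2 for $K_t$-minor-free graphs with at most $N(t)$ vertices and palettes of size $p$. Put $f=6\rho+2$.

We show by induction on $|V(G)|$ that, if $k\ge2p+3s$, then any two $k$-colourings $\alpha,\beta$ are connected by a sequence that recolours each vertex at most $f$ times. The argument adapts the look-ahead idea of Bousquet and Perarnau [3].

The empty graph is trivial. Otherwise, choose $X$ as in (6), and take a sequence for $G-X$ given by induction. It contains at most $fs$ moves at vertices of $\partial X$. Cut it into at most $f/2+1$ consecutive segments, each containing at most $2s$ such moves. During any one segment, at most $3s$ colours appear on $\partial X$. Extend the sequence to $G$ as follows.

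1. Choose $p$ colours that are absent from $\alpha(\partial X)$. By Theorem 2, we can recolour $G[X]$ into this palette in at most $\rho$ moves. These moves assign only colours of the palette, so they are valid in $G$.
2. Before each segment, choose $p$ colours that are not currently used on $X$ and do not appear on $\partial X$ during the segment. This is possible because $X$ uses at most $p$ colours and $k\ge2p+3s$. Transfer the colour classes of $X$ to distinct colours of the new palette, moving each vertex once. Then run the segment.
3. After the last segment, the colouring agrees with $\beta$ outside $X$. Fix a colouring $\varphi$ of $G[X]$ from a palette of $p$ colours absent from $\beta(\partial X)$. By Theorem 2, both the current colouring and $\beta$ can be changed to $\varphi$ on $X$ in at most $\rho$ moves valid in $G$. Perform the first of these sequences, followed by the reverse of the second.

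Each vertex of $X$ is recoloured at most $3\rho+f/2+1=f$ times, which completes the induction. Since $2p+3s=O(t)$, Theorem 1 follows. ∎

## References

[1] T. Böhme, K. Kawarabayashi, J. Maharry and B. Mohar, Linear connectivity forces large complete bipartite minors, *J. Combin. Theory Ser. B* 99 (2009).

[2] M. Bonamy, M. Heinrich, C. Legrand-Duchesne and J. Narboni, On a recolouring version of Hadwiger's conjecture, arXiv:2103.10684.

[3] N. Bousquet and G. Perarnau, Fast recoloring of sparse graphs, *European J. Combin.* 52 (2016).

[4] L. Cereceda, J. van den Heuvel and M. Johnson, Connectedness of the graph of vertex-colourings, *Discrete Math.* 308 (2008).

[5] M. Delcourt and L. Postle, Reducing linear Hadwiger's conjecture to coloring small graphs, *J. Amer. Math. Soc.* 38 (2025).

[6] P. Duchet and H. Meyniel, On Hadwiger's number and the stability number, *Ann. Discrete Math.* 13 (1982).

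[7] M. Dyer, A. Flaxman, A. Frieze and E. Vigoda, Randomly coloring sparse random graphs with fewer colors than the maximum degree, *Random Structures Algorithms* 29 (2006).

[8] J.-O. Fröhlich and T. Müller, Linear connectivity forces large complete bipartite minors: an alternative approach, *J. Combin. Theory Ser. B* 101 (2011).

[9] Y. Gu and R. Xu, A shorter proof of the linear list Hadwiger conjecture, arXiv:2610.01946.

[10] A. V. Kostochka, Lower bound of the Hadwiger number of graphs by their average degree, *Combinatorica* 4 (1984).

[11] M. Las Vergnas and H. Meyniel, Kempe classes and the Hadwiger conjecture, *J. Combin. Theory Ser. B* 31 (1981).

[12] S. Norin and L. Postle, Connectivity and choosability of graphs with no $K_t$ minor, *J. Combin. Theory Ser. B* 158 (2023). Numbering follows arXiv:2004.10367.

[13] S. Norin and R. Steiner, preprint proving the linear Hadwiger conjecture (2026), as cited in [9].

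[14] OpenAI, preprint proving the linear list Hadwiger conjecture (2026), as cited in [9].

[15] G. Parisi, On local equilibrium equations for clustering states, preprint (2002).

[16] L. Postle and D. R. Wood, Every $K_{t+1}$-minor-free graph is $200t$-colourable, arXiv:2612.07294.

[17] A. Thomason, An extremal function for contractions of graphs, *Math. Proc. Cambridge Philos. Soc.* 95 (1984).
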